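\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\1}{{\mathbf 1}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\ad}{ad}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\begin{document}

\title[Reconstruction from partition functions]
{Reconstruction of vertex operator algebras and their extensions from partition functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a simple unitary vertex operator algebra is determined by its partition
functions in all genera. This is the conjecture of Friedan and Shenker for unitary vertex
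operator algebras, and we assume neither rationality nor cofiniteness.
We prove a relative version for extensions, and we characterize fixed point subalgebras
by Casimir operators.
If all derivations of the algebra are inner, then it is determined among all self-dual
vertex operator algebras of CFT-type, unitary or not.
This reduces the uniqueness of the moonshine vertex operator algebra to a statement about
effective divisors on finitely many moduli spaces of curves.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:introduction}

Vertex operator algebras are usually compared through numerical data such as characters
and fusion rules. For a simple current extension $U$ of a tensor product $W \otimes V$,
Yamada and Yamauchi \cite{YY} showed under suitable hypotheses that the fusion rules for
$U$ and for $W$ can be computed from each other.
Such data do not determine the algebra. The lattice vertex operator algebras
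$V_{E_8 \oplus E_8}$ and $V_{D_{16}^+}$ are both simple current extensions of
$V_{D_8} \otimes V_{D_8}$, and they have the same character and the same fusion algebra.
In this paper, we look for numerical data that do determine a vertex operator algebra or
an extension.

Our setting is that of self-dual vertex operator algebras of CFT-type
(Hypothesis \ref{hypo:V}). Such an algebra $V$ has a partition function $Z_{V,g}$ in
each genus $g$, obtained by attaching $g$ handles to a sphere, see \eqref{eq:Z}.
The genus one function is equivalent to the character.
Friedan and Shenker \cite{FS} proposed that a conformal field theory is determined by its
partition functions in all genera.

Several partial results are known.
Gaberdiel and Volpato \cite{GV} showed that the partition functions of a holomorphic
theory determine its affine symmetry.
For even unimodular lattices the conjecture follows from the theorem of Codogni and
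Shepherd-Barron \cite{CSB} on stable Schottky forms.
Codogni \cite{Co} and Carpi and Codogni \cite{CC} related the partition functions of
holomorphic vertex operator algebras to Teichm\"uller modular forms and to the slope of
the moduli space of curves.
The latter paper, which is the closest to ours, studies the unitary case through the
subalgebra generated by Casimir operators. Its approach to reconstruction leads to further
conjectures, see \cite[Section 13]{CC}.

We prove that two simple unitary vertex operator algebras with the same partition
functions are isomorphic (Theorem \ref{thm:main}).
If one of them is strongly finitely generated, then a single sufficiently large genus is
enough. Likewise, a unitary extension of $W$ is determined by the higher genus correlation
functions of the fields in $W$ (Corollary \ref{cor:extension}).
We also show that the Casimir operators and the Virasoro operators generate exactly
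$V^{\Aut(V)}$ from the vacuum. More generally, a unitary conformal subalgebra is a fixed
point subalgebra if and only if it is stable under the Casimir operators
(Theorem \ref{thm:Casimir} and Corollary \ref{cor:Galois}).

Unitarity cannot simply be omitted (Proposition \ref{prop:example}).
However, if $V$ is unitary and all its derivations are inner, then the second algebra need
not be unitary (Theorem \ref{thm:one_sided}).
An important example is the moonshine vertex operator algebra $V^\natural$.
It follows that the uniqueness conjecture of Frenkel, Lepowsky, and Meurman \cite{FLM}, in
its full non-unitary form, holds unless $12\lambda - 2\delta$ is effective on
$\overline{\mathcal M}_g$ for some $g$ below a fixed bound (Corollary \ref{cor:slope}).
We do not prove the uniqueness conjecture itself. We also leave open whether two
non-unitary, rational, and $C_2$-cofinite algebras with the same partition functions must
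be isomorphic.

Our argument does not pass through the modules of a subalgebra.
By moving groups of insertion points far apart, we extract from the partition functions
every complete contraction of the three-point functions.
These contractions span the polynomial invariants of the structure constants under a
product of orthogonal groups.
The principle that a real tensor and its symmetry group can be recovered from contractions
is not new. It rests on Weyl's first fundamental theorem, and its general form is due to
Schrijver \cite{Sch}.

In Section \ref{sec:preliminaries} we define the partition functions and recall what we
need from invariant theory.
Section \ref{sec:unitary} treats unitary algebras, their extensions, and their fixed point
subalgebras.
In Section \ref{sec:nonunitary} we remove unitarity from one of the two algebras and
discuss $V^\natural$.

We follow \cite{FHL} for vertex operator algebras, and write
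$Y(u,z) = \sum_k u_{(k)} z^{-k-1}$ and $V_{\le m} = \bigoplus_{n \le m} V_n$.
Isomorphisms preserve the conformal vector $\omega$, and derivations annihilate it.

\section{Preliminaries}\label{sec:preliminaries}

This section contains the basic properties of correlation functions and three standard
facts about orthogonal groups.
Every vertex operator algebra below is assumed to satisfy the following.

\begin{hypothesis}\label{hypo:V}
$V$ is a self-dual vertex operator algebra of CFT-type.
\end{hypothesis}

\subsection{Invariant forms}

The algebra $V$ is simple, and it has a unique invariant bilinear form with
$(\1,\1) = 1$. The form is symmetric and non-degenerate, distinct weight spaces are
orthogonal, and $L(n)$ is adjoint to $L(-n)$, see \cite{FHL, Li}.
By uniqueness, isomorphisms preserve the form. Invariance gives
\begin{equation}\label{eq:invariance}
(\1, Y(u,z)v) = \bigl(e^{z^{-1}L(-1)} e^{zL(1)} (-z^{-2})^{L(0)} u,\, v\bigr).
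\end{equation}

We call $V$ unitary if it is equipped with an antilinear involutive automorphism $\theta$
such that the Hermitian form $(\theta u, v)$ is positive definite \cite{CKLW, DL}.
The fixed point set $V_\R$ of $\theta$ is then a real vertex operator algebra with a
positive definite form.

For dual bases $\{b_i\}$ and $\{b^i\}$ of $V_n$, let
$C_n = \sum_i b_i \otimes b^i$. We also set
\[
B_n(u,v) = (\1, Y(u,1)v) \qquad (u,v \in V_n).
\]

\begin{lemma}\label{lem:B}
The form $B_n$ is non-degenerate. The sequences $(B_n(C_n))_{n \ge 0}$ and
$(\dim V_n)_{n \ge 0}$ determine each other.
\end{lemma}

\begin{proof}
The case $n = 0$ is clear. Since $(L(1)V_1, \1) = 0$, we have $L(1)V_1 = 0$.
Thus $\bigoplus_{n \ge 1} V_n$ is an $\mathfrak{sl}_2$-module with positive weights, and
\[
V_n = \bigoplus_{h=1}^n L(-1)^{n-h} Q_h, \qquad Q_h = V_h \cap \ker L(1).
\]
By \eqref{eq:invariance}, $B_n(u,v) = (-1)^n (Au, v)$ with
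$A = \sum_{j \ge 0} L(-1)^j L(1)^j/(j!)^2$.
Each $L(-1)^jL(1)^j$ acts on $L(-1)^{n-h}Q_h$ by a non-negative scalar depending only on
$n$, $h$, and $j$. So $A$ acts there by a universal scalar $\kappa(n,h) \ge 1$, and
$\kappa(n,n) = 1$. Hence $B_n$ is non-degenerate, and
$B_n(C_n) = (-1)^n \sum_h \kappa(n,h) \dim Q_h$. This system is triangular in the numbers
$\dim Q_h$.
\end{proof}

\subsection{Partition functions}

Let $\Phi(u_1,z_1; \ldots; u_k,z_k)$ be the rational function whose expansion in
$|z_1| > \cdots > |z_k|$ is $(\1, Y(u_1,z_1) \cdots Y(u_k,z_k)\1)$.
It is translation invariant and symmetric in the pairs $(u_i,z_i)$.
For homogeneous vectors it is homogeneous of degree $-\sum_i \wt u_i$, and its only poles
are along the diagonals $z_i = z_j$, of order at most $\wt u_i + \wt u_j$.
Associativity gives the expansion
\begin{equation}\label{eq:OPE}
\Phi(u,z; v,w; \ldots) = \sum_k \Phi(u_{(k)}v, w; \ldots)(z-w)^{-k-1}
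\end{equation}
near $z = w$. We write $\Phi(\mathbf u, \mathbf x)$ for a list of insertions.

\begin{lemma}\label{lem:cluster}
Translate all points of $\mathbf x$ by $R$. As $R \to \infty$,
\[
\Phi(\mathbf u, \mathbf x + R; \mathbf v, \mathbf y)
= \Phi(\mathbf u, \mathbf x)\, \Phi(\mathbf v, \mathbf y) + O(R^{-2}).
\]
If $V_1 = 0$, then the error is $O(R^{-4})$.
\end{lemma}

\begin{proof}
Let $a_p \in V_p$ be the component of weight $p$ of
$Y(u_1,x_1) \cdots Y(u_k,x_k)\1$, regarded as a rational function of $\mathbf x$.
Define $b_r \in V_r$ from $(\mathbf v, \mathbf y)$ in the same way.
By associativity, the Laurent expansion of the left hand side at $R = \infty$ is
$\sum_{p,r} (\1, Y(a_p,R)b_r)$.
The $(p,r)$ term is a constant multiple of $R^{-p-r}$, and it vanishes if exactly one of
$p$ and $r$ is zero. The $(0,0)$ term is the stated product.
\end{proof}

Write $\Phi(C_n,w,z; \ldots)$ for $\sum_i \Phi(b_i,w; b^i,z; \ldots)$.
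The genus $g$ correlation functions of $V$ are
\begin{equation}\label{eq:Z}
Z_{V,g}(\mathbf u, \mathbf x) = \sum_{n_1, \ldots, n_g \ge 0}
\Phi(\mathbf u, \mathbf x; C_{n_1},w_1,z_1; \ldots; C_{n_g},w_g,z_g)\,
q_1^{n_1} \cdots q_g^{n_g}.
\end{equation}
They are formal power series in the $q_i$ whose coefficients are rational functions.
The \emph{partition function} $Z_{V,g}$ is the case of an empty list $\mathbf u$.
This is the usual expression in Schottky coordinates, see \cite{Co, CC}.
Setting $q_g = 0$ gives the corresponding function of genus $g-1$.
The coefficient of $q_1^n$ in $Z_{V,1}$ is $B_n(C_n)(w_1-z_1)^{-2n}$, so $Z_{V,1}$ is
equivalent to the character by Lemma \ref{lem:B}.

\subsection{Invariants of orthogonal groups}

Let $E = \bigoplus_{n=0}^m E_n$ be a finite dimensional graded Euclidean space.
Let $K = \prod_n O(E_n)$, and let $G = \prod_n O(E_n \otimes \C)$ be its complexification.
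Let $N$ be a finite dimensional real representation of $K$.

\begin{theorem}\label{thm:invariants}
\textup{(1)} \textup{(\cite[Chapter 5]{GW})}
The invariant tensors in $E_{n_1} \otimes \cdots \otimes E_{n_k}$ are spanned by the
products of the tensors $C_n \in E_n \otimes E_n$ taken over the perfect matchings that
pair factors of equal degree.

\textup{(2)} The algebra $\R[N]^K$ is finitely generated and separates the $K$-orbits in
$N$. Its complexification is $\C[N_\C]^G$.

\textup{(3)} \textup{(\cite{Bi}, \cite[Theorem 1.4]{Ke})}
If $d \in N$, then $Gd$ is closed in $N_\C$.
If all $G$-invariant polynomials take the same values at $d$ and at $d' \in N_\C$, then
there is a one-parameter subgroup $\gamma : \C^\times \to G$ such that
$\lim_{s \to 0} \gamma(s)d'$ exists and belongs to $Gd$.
\end{theorem}

\section{Unitary vertex operator algebras and their extensions}\label{sec:unitary}

To treat extensions at the same time, we allow marked vectors.
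A \emph{marking} of $V$ is a family $S = (s_\lambda)_{\lambda \in \Lambda}$ of homogeneous
vectors, with finitely many members of each weight. It may be empty.
When two marked algebras $(V,S)$ and $(V',S')$ are compared, the index set is the same and
$\wt s_\lambda = \wt s'_\lambda$. We say that they have \emph{the same partition functions}
if
\[
Z_{V,g}(s_{\lambda_1},x_1; \ldots; s_{\lambda_k},x_k)
= Z_{V',g}(s'_{\lambda_1},x_1; \ldots; s'_{\lambda_k},x_k)
\]
for all $g,k \ge 0$ and all $\lambda_1, \ldots, \lambda_k$.

\subsection{Structure tensors}

Let $\mathcal F_m$ be the finite dimensional space of functions
$p(z_1,z_2,z_3) \prod_{i<j}(z_i - z_j)^{-2m}$, where $p$ is a polynomial of degree at most
$6m$. Define a trilinear map $t_m$ from $V_{\le m}$ to $\mathcal F_m$, and linear forms
$\sigma_\lambda$ on $V_{\wt s_\lambda}$, by
\[
t_m(u,v,w) = \Phi(u,z_1; v,z_2; w,z_3), \qquad
\sigma_\lambda(v) = \Phi(s_\lambda,1; v,0).
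\]
Let $d_m = (t_m, (\sigma_\lambda)_{\wt s_\lambda \le m})$.
After identifying $V_{\le m}$ with $E \otimes \C$ by a graded isometry, $d_m$ is a point of
$N_\C$, where $N$ is a direct sum of tensor products of the $E_n$.
If $V$ is unitary and $S \subset V_\R$, then we take $E = (V_\R)_{\le m}$, and $d_m \in N$.

An \emph{$m$-isomorphism} is a graded isometry $V_{\le m} \to V'_{\le m}$ that carries
$d_m$ to $d'_m$. It restricts to an $(m-1)$-isomorphism.

\begin{lemma}\label{lem:iso}
\textup{(1)} An $m$-isomorphism $T$ satisfies $T\1 = \1$ and $Ts_\lambda = s'_\lambda$ for
$\wt s_\lambda \le m$. Moreover, $T(v_{(k)}w) = (Tv)_{(k)}Tw$ whenever $v$, $w$, and
$v_{(k)}w$ have weights at most $m$.

\textup{(2)} If an isomorphism $T : V \to V'$ of graded vertex algebras is an isometry on
$V_{\le 2}$, then $T\omega = \omega'$.

In particular, a compatible family of $m$-isomorphisms, $m \ge 0$, defines an isomorphism
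of marked vertex operator algebras.
\end{lemma}

\begin{proof}
We have $T\1 = \pm\1$, and $t_m(\1,\1,\1) = 1$ fixes the sign.
Since $B_n(u,v)$ is the value of $t_m(u,v,\1)$ at $z_1 - z_2 = 1$, the map $T$ preserves
$B_n$ for $n \le m$. If $u$ and $v_{(k)}w$ have weight $n$, then
\begin{equation}\label{eq:product}
B_n(u, v_{(k)}w) = \operatorname{Res}_{z=0}\, z^k\, t_m(u,v,w)(1,z,0).
\end{equation}
Also $\sigma_\lambda = B_n(s_\lambda, \cdot)$ for $n = \wt s_\lambda$.
Now (1) follows from Lemma \ref{lem:B}.

In (2), the map $T$ commutes with $L(-1)$. For $u \in V_1$ we get
\[
(L(1)T\omega, Tu) = (T\omega, TL(-1)u) = (L(1)\omega, u) = 0.
\]
So $x = T\omega - \omega'$ satisfies $L(1)x = 0$. Since $T$ is graded, $x_{(1)} = 0$.
Skew symmetry gives $0 = x_{(1)}\omega' = 2x - L(-1)L(1)x = 2x$.
\end{proof}

The next lemma is the link between partition functions and invariant theory.

\begin{lemma}\label{lem:contraction}
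Let $f$ be a $G$-invariant polynomial on $N_\C$.
Then $f(d_m)$ is a linear combination of iterated limits of values of coefficients of the
functions $Z_{V,g}(s_{\lambda_1},x_1; \ldots; s_{\lambda_k},x_k)$.
This expression depends only on $f$, and it involves finitely many $g$.

Similarly, let $f$ be an invariant polynomial on $N_\C \times (E_n \otimes \C)$ that is
linear in the second variable. Then $f(d_m,u)$ is such a combination for the functions
$Z_{V,g}(u,x; s_{\lambda_1},x_1; \ldots)$.
\end{lemma}

\begin{proof}
A homogeneous invariant of degree $r$ is obtained by pairing $d_m^{\otimes r}$ with an
invariant tensor. The evaluations at triples of distinct points span $\mathcal F_m^*$.
By (1) of Theorem \ref{thm:invariants}, $f(d_m)$ is therefore a linear combination of
numbers of the following form. Take a product of $r$ factors, each of which is
\[
\Phi(\cdot,z_1; \cdot,z_2; \cdot,z_3) \quad \text{or} \quad \Phi(s_\lambda,1; \cdot,0)
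\]
at fixed points. Group the free arguments into $g$ pairs, and insert
$C_{n_1}, \ldots, C_{n_g}$ into these pairs.

Translate the points of the $j$-th factor by $R_j$, with $R_r = 0$, and place all
insertions in a single function $\Phi$.
Since $\Phi$ is symmetric, the result is a value of the coefficient of
$q_1^{n_1} \cdots q_g^{n_g}$ in \eqref{eq:Z}.
Let $R_1, \ldots, R_{r-1}$ tend to infinity in turn.
By Lemma \ref{lem:cluster}, the limit is the original number.

In the second assertion, the matching pairs the index of $u$ with one of the free
arguments. This amounts to inserting $u$ there, and the rest of the argument is the same.
\end{proof}

For a strongly finitely generated algebra, one truncation is sufficient.

\begin{lemma}\label{lem:finite}
Suppose $V$ is strongly generated by $V_{\le h}$ with $h \ge 2$, and
$\dim V_n = \dim V'_n$ for all $n$.
If there is a $2h$-isomorphism $T$ for the empty markings, then $V \cong V'$.
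\end{lemma}

\begin{proof}
Let $a^1, \ldots, a^r$ be a homogeneous basis of $V_1 \oplus \cdots \oplus V_h$.
For $k \ge 0$, the vector $a^i_{(k)}a^j$ is a linear combination of monomials
$a^{i_1}_{(-k_1)} \cdots a^{i_p}_{(-k_p)}\1$ with all $k_l \ge 1$ and
$\sum_l \wt a^{i_l} < \wt a^i + \wt a^j$.
By Lemma \ref{lem:iso}, the same identities hold for the vectors $Ta^i$ in $V'$.

We claim that
\begin{equation}\label{eq:generators}
\Phi_V(a^{i_1},z_1; \ldots; a^{i_p},z_p) = \Phi_{V'}(Ta^{i_1},z_1; \ldots; Ta^{i_p},z_p).
\end{equation}
We use induction on $\sum_l \wt a^{i_l}$, the case $p = 0$ being trivial.
As functions of $z_1$, both sides vanish at infinity by Lemma \ref{lem:cluster}.
By \eqref{eq:OPE} and the above identities, their principal parts at $z_1 = z_l$ are the
same linear combinations of Laurent coefficients of correlation functions of generators
with smaller total weight. This proves the claim.

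Let $V''$ be the subalgebra of $V'$ generated by the $Ta^i$.
Define $\pi : V'' \to V$ by sending each monomial in the modes of the $Ta^i$, applied to
$\1$, to the corresponding monomial for the $a^i$.
Suppose a linear combination of the former monomials of weight $n$ is zero, and let
$x \in V_n$ be the corresponding combination of the latter.
By \eqref{eq:OPE} and \eqref{eq:generators}, $B_n(u,x) = 0$ for every monomial $u$.
So $x = 0$, and $\pi$ is well defined.
It is a surjective homomorphism of graded vertex algebras.
Comparing dimensions, we find that $V'' = V'$ and that $\pi$ is bijective.
Its inverse agrees with $T$ on $V_{\le h}$, so it preserves the conformal vector by
Lemma \ref{lem:iso}.
\end{proof}

\subsection{Reconstruction}

\begin{theorem}\label{thm:main}
Let $V$ and $V'$ be unitary, with markings $S \subset V_\R$ and $S' \subset V'_\R$.

\textup{(1)} If $(V,S)$ and $(V',S')$ have the same partition functions, then there is an
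isomorphism $T : V \to V'$ with $T\theta = \theta'T$ and $Ts_\lambda = s'_\lambda$ for all
$\lambda$. In particular,
\[
V \cong V' \quad \Longleftrightarrow \quad Z_{V,g} = Z_{V',g} \text{ for all } g.
\]

\textup{(2)} If $V$ is strongly finitely generated, then there is an integer $g_0$,
depending only on $V$, such that $Z_{V,g_0} = Z_{V',g_0}$ implies $V \cong V'$.
\end{theorem}

\begin{proof}
The genus one partition functions give $\dim V_n = \dim V'_n$ for all $n$.
Fix $m$, and identify both $(V_\R)_{\le m}$ and $(V'_\R)_{\le m}$ with $E$.
By Lemma \ref{lem:contraction}, every invariant polynomial takes the same value at $d_m$
and at $d'_m$.
By (2) of Theorem \ref{thm:invariants}, these points lie in one $K$-orbit.
Thus the set $X_m$ of $m$-isomorphisms that preserve the real forms is non-empty.
It is also compact, so the inverse limit of the $X_m$ is non-empty.
Lemma \ref{lem:iso} now gives the required isomorphism.
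The converse implication in (1) holds because isomorphisms preserve the invariant form.

For (2), choose $h$ as in Lemma \ref{lem:finite}, and take $m = 2h$ and the empty marking.
Choose $g_0 \ge 1$ at least as large as every genus that Lemma \ref{lem:contraction} uses
for a finite generating set of $\R[N]^K$.
The function $Z_{V,g_0}$ determines $Z_{V,g}$ for $g \le g_0$.
So $Z_{V,g_0} = Z_{V',g_0}$ implies that the characters agree and that $X_m$ is non-empty.
Lemma \ref{lem:finite} completes the proof.
\end{proof}

By a unitary extension of a unitary algebra $W$ we mean a unitary algebra that contains
$W$ as a subalgebra, with the same conformal vector and with an involution extending that
of $W$.

\begin{corollary}\label{cor:extension}
Let $U$ and $U'$ be unitary extensions of $W$.
There is an isomorphism $U \to U'$ that is the identity on $W$ if and only if
$Z_{U,g}(\mathbf u, \mathbf x) = Z_{U',g}(\mathbf u, \mathbf x)$ for all $g$ and all lists
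$\mathbf u$ of vectors in $W$.
\end{corollary}

\begin{proof}
Mark both algebras by a homogeneous basis of $W_\R$, and apply Theorem \ref{thm:main}.
\end{proof}

This applies in particular to unitary simple current extensions of a tensor product.
For tensor products themselves we have the following cancellation law.

\begin{corollary}\label{cor:cancel}
Let $W$ and $W'$ be unitary. If $W \otimes V \cong W' \otimes V$ for some $V$, or if
$W^{\otimes k} \cong W'^{\otimes k}$ for some $k \ge 1$, then $W \cong W'$.
\end{corollary}

\begin{proof}
We have $Z_{W \otimes V, g} = Z_{W,g} Z_{V,g}$ by \eqref{eq:Z}, and each of these series
has constant term $1$. In either case, $Z_{W,g} = Z_{W',g}$ for all $g$.
\end{proof}

\begin{corollary}\label{cor:independent}
Let $V^1, \ldots, V^r$ be pairwise non-isomorphic and unitary.
Then $Z_{V^1,g}, \ldots, Z_{V^r,g}$ are linearly independent over $\C$ for all
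sufficiently large $g$.
\end{corollary}

\begin{proof}
Evaluating a fixed coefficient of these $r$ series at a fixed point gives a vector in
$\C^r$. Let $A_g$ be the span of all such vectors. Then $A_g \subset A_{g+1}$, so the $A_g$
are eventually equal to a subspace $A$.
This subspace contains $(1, \ldots, 1)$. As it is closed, Lemma \ref{lem:cluster} shows
that it is stable under componentwise multiplication.
It separates the $r$ indices by Theorem \ref{thm:main}. Hence $A = \C^r$.
\end{proof}

\subsection{Fixed point subalgebras}

The \emph{Casimir operators} of $V$ are the operators $\sum_i (b_i)_{(k)} (b^i)_{(l)}$,
where $C_n = \sum_i b_i \otimes b^i$, $n \ge 0$, and $k,l \in \Z$.
They commute with every automorphism of $V$.
For a marking $S$, let $P_S$ be the smallest subspace that contains $\1$ and is stable
under the Casimir operators, the $L(k)$, and the $(s_\lambda)_{(k)}$.

\begin{theorem}\label{thm:Casimir}
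Let $V$ be unitary and $S \subset V_\R$. Let $H$ be the group of automorphisms of $V$ that
commute with $\theta$ and fix every $s_\lambda$. Then $P_S = V^H$.
In particular, $P_\emptyset = V^{\Aut(V)}$.
\end{theorem}

\begin{proof}
Clearly $P_S \subset V^H$, and both spaces are graded and $\theta$-stable.
Suppose they are different. Then for some $n$ there is a non-zero vector
$u \in V^H \cap (V_\R)_n$ orthogonal to $P_S$.

Let $H_m \subset K$ be the stabilizer of $d_m$.
By Lemma \ref{lem:iso}, $H$ is the inverse limit of the compact groups $H_m$.
The images of the $H_m$ in $O((V_\R)_n)$, $m \ge n$, form a descending chain of closed
subgroups. Their intersection is the image of $H$ by compactness.
Such a chain in a compact Lie group stabilizes. So we can choose $m$ such that $H_m$
fixes $u$.

The map $kd_m \mapsto ku$ is then a well-defined continuous equivariant map on the compact
orbit $Kd_m$. Approximate it uniformly by a polynomial map $N \to E_n$, and average over
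$K$. We obtain an equivariant polynomial map $F$ with $(F(d_m), u) \ne 0$.
By the second part of Lemma \ref{lem:contraction}, some function
$Z_{V,g}(u,x; s_{\lambda_1},x_1; \ldots)$ is non-zero.

Expand a non-zero coefficient of this function in the region
$|x| > |x_1| > \cdots > |w_1| > |z_1| > \cdots > |z_g|$.
Every term is a multiple of $(\1, Y(u,x)p)$ with $p \in P_S$.
But the orthogonal complement of $P_S$ is stable under $L(0)$ and $L(\pm 1)$, so all these
terms vanish by \eqref{eq:invariance}. This is a contradiction.

For the empty marking, $P_\emptyset \subset V^{\Aut(V)} \subset V^H = P_\emptyset$.
\end{proof}

\begin{corollary}\label{cor:Galois}
Let $U$ be a unitary extension of $W$. Then $W$ is the fixed point subalgebra of a group of
automorphisms of $U$ if and only if $W$ is stable under the Casimir operators of $U$.
\end{corollary}

\begin{proof}
Necessity is clear. For sufficiency, let $S$ be a homogeneous basis of $W_\R$.
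Then $P_S = W$, and Theorem \ref{thm:Casimir} applies.
\end{proof}

\section{Comparison with non-unitary vertex operator algebras}\label{sec:nonunitary}

In this section all markings are empty, so that $d_m = t_m$.

\subsection{Inner derivations}

We first show that Theorem \ref{thm:main} fails without some assumption.

\begin{proposition}\label{prop:example}
There is a vertex operator algebra satisfying Hypothesis \ref{hypo:V} that has the same
partition functions as the Heisenberg vertex operator algebra of rank six, and is not
isomorphic to it.
\end{proposition}

\begin{proof}
For $a \in \C$, let $\mathfrak g_a$ have basis $x_i, y_i$, $1 \le i \le 3$, with
$[x_i,x_j] = a \sum_k \varepsilon_{ijk} y_k$ and with the $y_i$ central.
The symmetric form for which the $x_i$ and the $y_i$ span dual isotropic subspaces is
invariant, and the Casimir element acts as zero on $\mathfrak g_a$.
So the universal affine vertex algebra $V^a$ of $\mathfrak g_a$ at level one has the
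Sugawara vector $\sum_i (x_i)_{(-1)} y_i$.
We have $L(1)V^a_1 = 0$, so $V^a$ has a normalized invariant form \cite{Li}.
The algebra $V^0$ is the Heisenberg algebra of rank six.

The scaling $x_i \mapsto sx_i$, $y_i \mapsto s^{-1}y_i$ shows that all $V^a$ with $a \ne 0$
are isomorphic. This scaling has determinant one on each weight space with respect to the
Poincar\'e--Birkhoff--Witt basis.
Thus each Gram determinant is a polynomial in $a$ that is constant for $a \ne 0$.
It equals its value at $a = 0$, which is non-zero. So $V^a$ is self-dual.

It follows that each coefficient of $Z_{V^a,g}$ is a polynomial in $a$, again constant for
$a \ne 0$. Hence $Z_{V^1,g} = Z_{V^0,g}$.
The two algebras are not isomorphic, since their weight one Lie algebras are not.
\end{proof}

The scaling in this example is generated by an outer derivation of $V^0$.
The next theorem shows that such derivations are the only obstacle.
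A derivation is called \emph{inner} if it equals $J_{(0)}$ for some $J \in V_1$.

\begin{theorem}\label{thm:one_sided}
Let $V$ be unitary, and assume that all derivations of $V$ are inner.
Let $V'$ be any vertex operator algebra satisfying Hypothesis \ref{hypo:V}.

\textup{(1)} If $Z_{V,g} = Z_{V',g}$ for all $g$, then $V \cong V'$.

\textup{(2)} If $V$ is strongly finitely generated, then there is an integer $g_0$,
depending only on $V$, such that $Z_{V,g_0} = Z_{V',g_0}$ implies $V \cong V'$.
\end{theorem}

\begin{proof}
Let $G_m$ be the group of graded complex isometries of $V_{\le m}$, and let
$\mathfrak h_m$ be the Lie algebra of the stabilizer of $t_m$ in $G_m$.
An element of $\varprojlim \mathfrak h_m$ exponentiates to automorphisms of $V$ by
Lemma \ref{lem:iso}, so it is a derivation.

Fix $n \ge 2$. The spaces $\mathfrak h_m$ are finite dimensional.
So for some $m \ge n$, the image of $\mathfrak h_m$ in $\mathfrak h_n$ equals the image of
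the inverse limit. We fix such an $m$, which depends only on $V$ and $n$.
Then every element of $\mathfrak h_m$ agrees on $V_{\le n}$ with an inner derivation.

Assume that $V$ and $V'$ have the same character, and that $t_m$ and $t'_m$ have the same
invariants. We claim that there is an $n$-isomorphism from $V$ to $V'$.

By (3) of Theorem \ref{thm:invariants}, we can identify $V'_{\le m}$ with $V_{\le m}$ by a
graded isometry in such a way that
\[
\lim_{s \to 0} \gamma(s) t'_m = t_m
\]
for a one-parameter subgroup $\gamma(s) = s^D$ of $G_m$.
The group $\gamma$ acts trivially in weight zero, so the two vacuum vectors are
identified. It fixes the limit $t_m$, so $D \in \mathfrak h_m$.
From now on we restrict everything to weights at most $n$.
There $D = J_{(0)}$ for some $J \in V_1$.
Since $DJ = J_{(0)}J = 0$, the vector $J$ is fixed by $\gamma$.

Regard $J$ as a vector of $V'_1$, and let $D'$ be its zero mode in $V'$.
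This is a derivation of $V'$. Hence $D'$ belongs to the Lie algebra $\mathfrak g$ of $G_n$
and annihilates $t'_n$.
By \eqref{eq:product} and Lemma \ref{lem:B}, the products determined by $\gamma(s)t'_n$
converge to those determined by $t_n$. As $J$ is fixed, this gives
\[
\lim_{s \to 0} \gamma(s) D' \gamma(s)^{-1} = D.
\]
Let $\mathfrak g_j$ be the eigenspace of $\ad D$ on $\mathfrak g$ with eigenvalue
$j \in \Z$. The last limit says that $D' = D + \sum_{j>0} X_j$ with $X_j \in \mathfrak g_j$.

If $j$ is the least index with $X_j \ne 0$, then conjugation by $\exp(X_j/j)$ removes
$X_j$ and changes only the terms of larger index.
After finitely many steps we obtain $\nu \in G_n$ with
\[
\nu D' \nu^{-1} = D, \qquad \lim_{s \to 0} \gamma(s)\nu\gamma(s)^{-1} = 1.
\]
Then $D$ annihilates $\nu t'_n$, so this tensor is fixed by $\gamma$. Therefore
\[
\nu t'_n = \lim_{s \to 0} \bigl(\gamma(s)\nu\gamma(s)^{-1}\bigr) \gamma(s) t'_n = t_n,
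\]
which proves the claim.

Under the assumption of (1), Lemma \ref{lem:contraction} and the claim show that the set
$X_n$ of $n$-isomorphisms is non-empty for every $n$.
For $m \ge n$, the image of $X_m$ in $X_n$ is a coset of an algebraic subgroup of $G_n$, so
it is Zariski closed. These images stabilize as $m$ grows.
The stable images form an inverse system of non-empty sets with surjective maps, so
$\varprojlim X_n$ is non-empty. Now (1) follows from Lemma \ref{lem:iso}.

For (2), take $n = 2h$ with $h$ as in Lemma \ref{lem:finite}, and let $m$ be as above.
Choose $g_0 \ge 1$ large enough for a finite set of generators of the invariants of $t_m$.
Then the claim and Lemma \ref{lem:finite} give the assertion.
\end{proof}

\begin{remark}
The hypothesis on derivations holds whenever $\Aut(V)$ is finite, since derivations
exponentiate. It also holds for the vertex operator algebras of positive definite even
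lattices \cite{DN}. It holds for the simple affine vertex operator algebras of simple Lie
algebras at positive integral levels, because they are generated by a semisimple Lie
algebra $V_1$.
\end{remark}

\subsection{The moonshine vertex operator algebra}

The algebra $V^\natural$ is unitary and its automorphism group is finite \cite{FLM, DL}.
It is $C_2$-cofinite \cite{DLM}, and hence strongly finitely generated \cite{GN}.
So Theorem \ref{thm:one_sided} gives the following.

\begin{corollary}\label{cor:moonshine}
There is an integer $g_0$ such that every self-dual vertex operator algebra $V$ of CFT-type
with $Z_{V,g_0} = Z_{V^\natural,g_0}$ is isomorphic to $V^\natural$.
\end{corollary}

We call $V$ holomorphic if it is rational and $C_2$-cofinite and is its own only
irreducible module. The uniqueness conjecture states that a holomorphic $V$ with central
charge $24$ and $V_1 = 0$ is isomorphic to $V^\natural$.
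Let $\lambda$ be the Hodge class on the moduli stack $\overline{\mathcal M}_g$, and let
$\delta = \sum_i \delta_i$ be the class of the boundary.

\begin{theorem}[\cite{Co, CC}]\label{thm:Teich}
Let $V$ be holomorphic of central charge $c$, and let $g \ge 2$.
Then $Z_{V,g}$ converges for small $q_i$.
Up to a nowhere vanishing factor depending only on $c$ and $g$, it is the expression in
Schottky coordinates of a section of $\lambda^{\otimes c/2}$ over
$\overline{\mathcal M}_g$.
\end{theorem}

The computation of vanishing orders in the next proof is that of \cite{Co, CC}.
The new step is that a counterexample must have a different partition function.

\begin{corollary}\label{cor:slope}
If the uniqueness conjecture is false, then $12\lambda - 2\delta$ is effective on
$\overline{\mathcal M}_g$ for some $g$ with $2 \le g \le g_0$, where $g_0$ is as in
Corollary \ref{cor:moonshine}.
\end{corollary}

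\begin{proof}
Let $V$ be a counterexample. It has the same character as $V^\natural$ by modular
invariance \cite{Zhu}.
By Corollary \ref{cor:moonshine}, the least $g$ for which
$F = Z_{V,g} - Z_{V^\natural,g}$ is non-zero satisfies $2 \le g \le g_0$.
By Theorem \ref{thm:Teich}, $F$ defines a non-zero section of $\lambda^{\otimes 12}$.

The coefficient of $q_g^0$ in $F$ vanishes by the minimality of $g$, and the coefficient of
$q_g^1$ vanishes because both weight one spaces are zero.
So the section vanishes to order at least two along $\delta_0$.

For $0 < i < g$, translate the points of the first $i$ handles by $R$.
As $R \to \infty$, the curve acquires a separating node with smoothing parameter
$-R^{-2}$. By Lemma \ref{lem:cluster} and the minimality of $g$, every coefficient of $F$
is $O(R^{-4})$. So the section vanishes to order at least two along the separating
boundary divisors as well.
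\end{proof}

\begin{remark}
The weak form of the slope conjecture of Harris and Morrison \cite{HM} asserts that every
effective divisor on $\overline{\mathcal M}_g$ has slope greater than $6$.
By Corollary \ref{cor:slope}, its validity for $g \le g_0$ implies the uniqueness of
$V^\natural$, without any assumption of unitarity or on the Griess algebra.
We have not computed a value for $g_0$.
\end{remark}

\end{document}
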